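\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\stat}[2]{\par\medskip\noindent\textbf{#1}.$-${\itshape #2}\par\medskip}
\newcommand{\pf}{\noindent\textit{Proof}.$-$}
\newcommand{\head}[1]{\par\bigskip\centerline{\textsc{#1}}\medskip}
\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\centerline{\textbf{COMPLETE K\"AHLER MANIFOLDS WHOSE TANGENT}}
\centerline{\textbf{BUNDLE HAS A LIPSCHITZ SPLITTING}}

\head{Introduction}

Let $X$ be a connected complete K\"ahler manifold and let
$T_X=E_1\oplus\cdots\oplus E_k$ be a decomposition into holomorphic
subbundles, with projections $P_1,\ldots,P_k$. Two general theorems say that
such a decomposition comes from a product structure on the universal cover
$\tilde X$. In de Rham's theorem ([R]) the manifold is arbitrary, but the
$P_i$ must be parallel. In Beauville's conjecture ([B]) the metric is
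arbitrary and the partial sums of the $E_i$ are only assumed integrable, but
$X$ must be compact. Druel proved this conjecture for sums of line bundles on
projective manifolds ([D]). After further cases ([BPT], [H], [DPPT]), it was
recently proved for two summands of any rank ([O1]).

We prove a theorem which contains both results. Call the decomposition
\textit{Lipschitz} if the $P_i$ and their covariant derivatives $\nabla P_i$
are bounded on $X$.

\stat{Theorem 1}{Let $X$ be a complete K\"ahler manifold with a Lipschitz
decomposition $T_X=E_1\oplus\cdots\oplus E_k$. Assume that
$\oplus_{i\in I}E_i$ is integrable for every $I\subset\{1,\ldots,k\}$. Then
there is a biholomorphism $\tilde X\simeq X_1\times\cdots\times X_k$ under
which $E_i$ lifts to the tangent bundle of the $i$-th factor.}

Nothing is assumed about curvature, injectivity radius or volume. The theorem
becomes false if one drops the bound on the $P_i$, the bound on the
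$\nabla P_i$, or the K\"ahler condition; examples are given at the end.

Integrability is automatic on non-uniruled projective manifolds ([D] thm.~2
for line bundles, [H] in general). Here is a counterpart for complete
manifolds. Let $D$ be the unit disc. We call $X$ \textit{uniformly hyperbolic}
if $|\varphi'(0)|$ is bounded over all holomorphic maps $\varphi:D\to X$. By
the Ahlfors--Schwarz lemma, this holds when the holomorphic sectional
curvature is at most a negative constant.

\stat{Theorem 2}{On a uniformly hyperbolic complete K\"ahler manifold, all
partial sums of a Lipschitz decomposition are integrable. The conclusion of
Theorem~1 therefore holds.}

\stat{Corollary 1}{If $X$ has bounded sectional curvature, Theorems 1 and 2
hold for every holomorphic decomposition with bounded projections.}

We also obtain Beauville's conjecture along the leaves of an arbitrary regular
foliation. The leaves may be dense, and no transverse invariant measure is
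needed.

\stat{Corollary 2}{Let $\mathcal F$ be a regular holomorphic foliation on a
compact K\"ahler manifold and let $T_{\mathcal F}=E_1\oplus\cdots\oplus E_k$
be a holomorphic decomposition. Assume either that all partial sums are
integrable, or that no non-constant entire curve is tangent to $\mathcal F$.
Then the universal cover of every leaf is a product, compatibly with the
decomposition. If the $E_i$ are line bundles, it is a product of Riemann
surfaces.}

We show that a disc tangent to $E_1$ and a disc tangent to $E_2$ always span a
bidisc. The plan comes from [O1]: one first fills Hartogs figures, and then
crosses a convex boundary by means of a bound on the areas of tangent discs.
We take that bound from [O1]. Compactness is used there to apply Ivashkovich's
extension theorem ([I]), to pass from small area to small diameter, and to have
product charts of uniform size. None of these is available in our setting. The
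main new ingredient is a Hartogs theorem with arbitrary complete target
(Proposition~1), proved by potential theory. The other two uses of compactness
are replaced by estimates on lengths.

\head{Proof of the Theorems}

Until the proof of Theorem 1, $(X,\omega)$ is a complete K\"ahler manifold and
$T_X=E_1\oplus E_2$ is a Lipschitz decomposition. Integrability is not assumed
before Lemma~5. After multiplying the metric by a constant, we have
$$|P_iv|\le\Lambda|v|,\qquad |(\nabla_uP_i)v|\le\tfrac12|u|\,|v|$$
for some $\Lambda$. Norms are normalized so that a holomorphic curve $\varphi$
has length element $|\varphi'||dz|$ and area density $|\varphi'|^2$. Integrals
over plane domains are taken with respect to Lebesgue measure. A holomorphic
map on a set which is not open means a map defined near that set.

A holomorphic map $f(x,y)$ from a subset of $\C^2$ to $X$ is \textit{split} if
$f_x\in E_1$ and $f_y\in E_2$. These are the boxes of [O1] and [O2]. The
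property is preserved by analytic continuation. We always write
$$p=|f_x|,\qquad q=|f_y|,$$
and the length of a path in the source means the length of its image.

Differentiating $P_2f_x=0$ and $P_1f_y=0$ gives
$$\nabla_yf_x=\nabla_xf_y=-(\nabla_{f_y}P_2)f_x-(\nabla_{f_x}P_1)f_y.$$
This vector has norm at most $pq$, and
$\nabla_{\bar y}f_x=\nabla_{\bar x}f_y=0$. Thus $|d_yp|\le pq$ and
$|d_xq|\le pq$, and Gronwall's lemma yields
\begin{equation}
p(x,y')\le p(x,y)\exp\int_y^{y'}q\,|dy|,\qquad
q(x',y)\le q(x,y)\exp\int_x^{x'}p\,|dx|,
\end{equation}
along any path on which the other variable is constant.

\stat{Lemma 1}{For every compact set $K\subset X$ there is $\eta>0$ with the
following property. Let $U,V\subset\C$ be bounded convex domains, and let
$a:U\to X$ and $b:V\to X$ be holomorphic curves tangent to $E_1$ and $E_2$,
with $a(x_0)=b(y_0)\in K$. If $\mathrm{diam}(U)\sup|a'|\le\eta$ and
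$\mathrm{diam}(V)\sup|b'|\le\eta$, there is a split map $f$ on $U\times V$
with $f(\cdot,y_0)=a$ and $f(x_0,\cdot)=b$. The germ of a split map at
$(x_0,y_0)$ is determined by these two restrictions.}

\pf We may assume that $x_0=y_0=0$ and that $U$ and $V$ have diameter $1$.
Cover $K$ by finitely many charts, and work in one of them, translated so that
$a(0)=0$. A split map satisfies
\begin{equation}
f_{xy}=-(dP_2\cdot f_y)P_1f_x-(dP_1\cdot f_x)P_2f_y.
\end{equation}
This equation determines all Taylor coefficients from $a$ and $b$, which gives
uniqueness.

Write $f=a(x)+b(y)+\int_0^x\!\int_0^yw$, where $w$ is holomorphic on
$U\times V$ and $\sup|w|\le\eta$. The right side of (2) is $O(\eta^2)$, and
its Lipschitz constant in $w$ is $O(\eta)$. For small $\eta$ the contraction
principle therefore solves (2). Since $P_i^2=P_i$, every derivative of $P_i$
maps $E_1$ to $E_2$ and $E_2$ to $E_1$. So (2) implies
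$$\partial_y(P_2f_x)=(dP_2\cdot f_y)P_2f_x.$$
As $P_2f_x$ vanishes for $y=0$, it vanishes identically. In the same way
$P_1f_y=0$.

\stat{Lemma 2}{Let $I,J\subset\C$ be compact convex sets, and let $a$ and $b$
be holomorphic curves on $I$ and $J$, tangent to $E_1$ and $E_2$, with
$a(x_0)=b(y_0)$. Let $f$ be the split germ which they define at $(x_0,y_0)$.
\begin{itemize}
\item[\rm(i)] The germ $f$ extends to $\{x_0\}\times J$ and to
$I\times\{y_0\}$.
\end{itemize}
Assume further that $I=[x_0,x_1]$ and $J=[y_0,y_1]$ are segments.
\begin{itemize}
\item[\rm(ii)] If $f$ extends to $[x_0,x_1)\times J$, with $p$ and $q$ bounded
there, then it extends to $I\times J$.
\item[\rm(iii)] If $a_{|I}$ and $b_{|J}$ have length at most $1/3$, then $f$
extends to $I\times J$.
\end{itemize}}

\pf (i) Cover $J$ by small discs $V$. By Lemma 1, applied with $U$ as small as
necessary, any split germ at a point of $\{x_0\}\times V$ which restricts to
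$b$ extends to $\{x_0\}\times V$. The monodromy theorem gives the assertion.

(ii) The image of $[x_0,x_1)\times J$ is bounded, so it lies in a compact set
$K$ by completeness. Choose $x'\in[x_0,x_1)$ and a subdivision $(t_j)$ of $J$,
starting at $y_0$, such that $|x_1-x'|\sup p<\eta$ and
$|t_{j+1}-t_j|\sup q<\eta$. Apply Lemma~1 successively to thin neighbourhoods
of the rectangles $[x',x_1]\times[t_j,t_{j+1}]$, with data $f(\cdot,t_j)$ and
$f(x',\cdot)$. By uniqueness each new map agrees with $f$ along the part
$x\ne x_1$ of its rectangle. The bound on $p$ thus persists for the next step.

(iii) The set of $x\in I$ such that $f$ extends to $[x_0,x]\times J$ is open,
and it contains $x_0$ by (i). For such $x$, let $m(x)$ be the largest length
of a horizontal or vertical segment in that rectangle. By (1), $m\le e^m/3$,
so $m\neq1$. Since $m$ is continuous and $m(x_0)\le1/3$, we have $m<1$. Then
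$p$ and $q$ are bounded by (1), and the set is closed by (ii).

\medskip
We now turn to Hartogs figures. The following notation is used in Lemmas 3 and
4. Let $U\subset\C$ be a disc, let $A=\{r\le|y|\le1\}$ with $0<r<1$, and let
$f$ be a split map on $\bar U\times A$. A point of $U$ is \textit{regular} if
it has a neighbourhood $N$ such that $f$ extends to $N\times\bar D$. Let $W$
be a connected component of the open set of regular points. Thus $f$ is
defined on $W\times\bar D$.

Fix $\chi\in C_c^\infty(D)$ with $0\le\chi\le1$ and $\chi=1$ near
$\{|y|\le r\}$. The kernel $G(y,\zeta)=\frac1{2\pi}\log(|y-\zeta|/2)$ is
negative on $D\times D$. For $x\in W$ consider the density
$g=\chi\, q(x,\cdot)^2$, its potential and its energy:
$$\psi(x,y)=\int_DG(y,\cdot)\,g\le0,\qquad
\mathcal E(x)=\int_D\psi(x,\cdot)\,g.$$

\stat{Lemma 3}{There is a constant $C$ such that, for all $x\in W$,
\begin{itemize}
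\item[\rm(i)] $\int_D(p^2+q^2)(x,\cdot)\le C$;
\item[\rm(ii)] $|d_x\int_D\theta q^2|\le C\sup|d\theta|$ for every
$\theta\in C_c^\infty(D)$;
\item[\rm(iii)] $\Delta_x\psi\ge\chi p^2-C$ and $\Delta\mathcal E\ge-C$.
\end{itemize}}

\pf Since $f^*\omega$ is closed, there is locally a real function $u$ with
$p^2=u_{x\bar x}$, $q^2=u_{y\bar y}$ and
$h:=\langle f_x,f_y\rangle=u_{x\bar y}$. Hence
$$\partial_xq^2=\partial_yh,\qquad\Delta_xq^2=\Delta_yp^2,\qquad|h|\le pq.$$
The differential of $\int_Dg$ is the fibre integral of $d\chi\wedge f^*\omega$.
This is a smooth closed $1$-form on the whole of $\bar U$, so it has a bounded
primitive. As $W$ is connected, $\int_Dg$ is bounded, and so is $\int_Dq^2$.

Let $C_0>0$ bound $p$ on $\bar U\times A$. The function $v=\log^+(p/C_0)$
vanishes on $\partial D$ and satisfies $|d_yv|\le q$. It is therefore bounded
in $W_0^{1,2}(D)$. By Trudinger's inequality ([T]), $\int_De^{2v}$ is bounded
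on bounded subsets of $W_0^{1,2}(D)$. This proves (i). Assertion (ii) follows,
because $\partial_x\int\theta q^2=-\int\theta_yh$ and $\int|h|$ is bounded by
(i).

We have
$$g_x=\partial_y(\chi h)+e_1,\qquad
g_{x\bar x}=\partial_y\partial_{\bar y}(\chi p^2)+e_2,$$
where $e_1$ and $e_2$ vanish outside the support of $d\chi$ and are therefore
uniformly bounded. The second formula gives $\Delta_x\psi=\chi p^2+O(1)$.

Put $[\alpha,\beta]=\iint G(y,\zeta)\alpha(y)\overline{\beta(\zeta)}$. Then
$\mathcal E=[g,g]$ and
$\mathcal E_{x\bar x}=2[g_{x\bar x},g]+2[g_x,g_x]$. For smooth functions with
compact support, integration by parts gives
$$[\partial_y\partial_{\bar y}\alpha,\beta]=\frac14\int\alpha\bar\beta,\qquad
[\partial_y\alpha,\partial_y\alpha]=-\frac14\int|\alpha|^2.$$
The potentials of $e_1$ and $e_2$ are bounded together with their first
derivatives. So the terms involving $e_1$ or $e_2$ are
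$O(1+\int g+\int|h|)=O(1)$. We obtain
$$\Delta\mathcal E=2\int_D\chi^2\,(p^2q^2-|h|^2)+O(1),$$
which completes the proof of (iii).

\medskip
The next lemma is the heart of the argument. Although the curvature of $X$ is
arbitrary, a singularity cannot form unless a definite amount of area
concentrates.

\stat{Lemma 4}{There is an absolute constant $\varepsilon_0>0$ with the
following property. Let $B\subset W$ be a disc whose boundary contains a point
$x_0\in U$ which is not regular. Then there is $y_0$, with $|y_0|\le r$, such
that
\begin{itemize}
\item[\rm(i)] $\sup_{x\in B}\int_{D(y_0,s)}q(x,\cdot)^2\ge\varepsilon_0$ for
every $s\in(0,1-r)$;
\item[\rm(ii)] $\int_Bp(\cdot,y_0)^2=+\infty$.
\end{itemize}}

\pf Write $B=D(x_1,\rho)$ and let $Q>0$ bound $q(x_1,\cdot)$ on $\bar D$. For
$(x,y)\in B\times\bar D$, let $\ell(x,y)$ be the infimum of the lengths of the
paths from $(x_1,y)$ to $(x,y)$ in $B\times\{y\}$. We claim that
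\begin{equation}
q\le Qe^{\ell},\qquad|e^{-\ell(x,y)}-e^{-\ell(x,y')}|\le Q|y-y'|.
\end{equation}
The first inequality is (1). For the second, fix a path from $x_1$ to $x$ in
$B$. Let $L(y)$ be its length at height $y$, and $L_t(y)$ its length up to
time $t$. Then
$$|d_yL|\le\int pq\,|dx|\le Q\int e^{L_t}\,dL_t\le Qe^L.$$
So $e^{-L}$ is $Q$-Lipschitz, and we take the supremum over all paths.

\textit{Choice of $y_0$.} Suppose that $\ell(\cdot,y)$ is bounded on
$[x_1,x_0)$ for each $y\in\bar D$. The infimum of $e^{-\ell(\cdot,y)}$ on this
segment is then a positive Lipschitz function of $y$, so the bound is uniform.
By (3), $q$ is bounded on $[x_1,x_0)\times\bar D$. By (1), applied to paths
starting in $A$, so is $p$. Lemma 2(ii) now extends $f$ to
$[x_1,x_0]\times[1,y]$ for every $y\in\bar D$.

We get in this way a map on a small bidisc centred at each point $(x_0,y)$. It
agrees with $f$ on the intersection of the bidisc with $B\times D$, which is
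convex. These maps therefore glue, and $x_0$ is regular, a contradiction. Hence
there is $y_0$ such that $\ell(\cdot,y_0)$ is unbounded on $[x_1,x_0)$. We have
$|y_0|<r$, since $p$ is bounded on $\bar U\times A$.

From now on we write $\ell=\ell(\cdot,y_0)$. It suffices to prove (i) for
$s\le1/(2Q)$. Fix such an $s$, and let $m>0$ be any upper bound for the
integrals in (i); one exists by Lemma~3. The constants $C$ below may depend on
$B$, $s$ and $m$.

\textit{Two pointwise estimates.} Let $x\in B$ and $\sigma=se^{-\ell(x)}$. By
(3) we have $q(x,\cdot)\le1/\sigma$ on $D(y_0,\sigma)$. In the slice
$\{x\}\times\bar D$, the mean length of the rays from $y_0$ to $\partial D$ is
$\frac1{2\pi}\int_Dq/|y-y_0|$. The disc $|y-y_0|\le\sigma$ contributes at most
$1$. By the Cauchy--Schwarz inequality, the annulus $\sigma\le|y-y_0|\le s$
contributes at most $\sqrt{m\ell(x)}$, and the remaining region at most $C$.
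Applying (1) to a shortest ray, we get
\begin{equation}
p(x,y_0)\le C\exp\sqrt{m\ell(x)}.
\end{equation}
Next, integrate against $g$ the inequality
$$\log\frac2{|y-y_0|}\le\log\frac2s+\ell(x)\mathbf 1_{D(y_0,s)}(y)
+\log^+\frac\sigma{|y-y_0|}.$$
This gives
\begin{equation}
-\psi(x,y_0)\le m\ell(x)+C.
\end{equation}

\textit{A lower bound for $\ell$.} The function $\ell$ is locally Lipschitz,
with $|d\ell|\le p(\cdot,y_0)$. Put $F(t)=\int_t^\infty e^{-\sqrt{mu}}\,du$.
By (4), $F\circ\ell$ is Lipschitz on $B$. It tends to $0$ along a sequence
converging to $x_0$, so $F(\ell(x))\le C|x-x_0|$. Since
$F(t)\ge e^{-\sqrt{m(t+1)}}$, it follows that
$$\sqrt{m(\ell(x)+1)}\ge-\log|x-x_0|-C\qquad(x\in B).$$
For $j\geq 0$ let $B_j\subset B$ be the disc with centre $x_0+2^{-j}(x_1-x_0)$
and radius $2^{-j}\rho$. Let $tB_j$ denote the concentric disc dilated by $t$,
and let $\ell_j$ be the mean of $\ell$ on $\frac12B_j$. We have shown that
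\begin{equation}
\liminf_{j\to\infty}\frac{\sqrt{\ell_j}}j\ge\frac{\log2}{\sqrt m}.
\end{equation}

\textit{An upper bound for $\ell$.} Both $\frac12B_j$ and $\frac12B_{j+1}$ lie
in $\frac34B_j$. Poincar\'e's inequality gives
\begin{equation}
(\ell_{j+1}-\ell_j)^2\le\kappa_1\int_{\frac34B_j}p(\cdot,y_0)^2,
\end{equation}
with an absolute constant $\kappa_1$. If (ii) failed, we would have
$\ell_j=O(j)$, contradicting (6). This proves (ii).

By Lemma 3(iii), for a suitable $C$ the function
$\psi_0=\psi(\cdot,y_0)+C(|x-x_1|^2-\rho^2)$ satisfies $\psi_0\le0$ and
$\Delta\psi_0\ge p(\cdot,y_0)^2$ on $B$. On $B_j$ it is therefore at most the
Green potential of $p(\cdot,y_0)^2$. The Green function of $B_j$ is bounded
above on $\frac12B_j\times\frac34B_j$ by an absolute negative constant. Hence
$$\int_{\frac34B_j}p(\cdot,y_0)^2\le-\kappa_2\psi_0(x)
\qquad(x\in\tfrac12B_j),$$
with $\kappa_2$ absolute. Average over $\frac12B_j$ and use (5) and (7). With
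$\kappa=\kappa_1\kappa_2$, we find
$$(\ell_{j+1}-\ell_j)^2\le\kappa m(\ell_j+C).$$
Thus $\sqrt{\ell_{j+1}+C}\le\sqrt{\ell_j+C}+\frac12\sqrt{\kappa m}$.
Comparison with (6) gives $m\ge2\log2/\sqrt\kappa$. We take this number as
$\varepsilon_0$.

\stat{Proposition 1}{Let $U\subset\C$ be a domain, $U_0\subset U$ a non-empty
open set, and $0<r<1$. Every split map on
$(U\times\{r<|y|<1\})\cup(U_0\times D)$ extends to $U\times D$.}

\pf Shrink the annulus, rescale $y$, and suppose that some point of $U$ is not
regular. Replace $U$ by a small disc centred at a boundary point of the set of
regular points. We are then in the setting of Lemmas 3 and 4, with
$\emptyset\ne W\ne U$. No point of $U\cap\partial W$ is regular.

Let $x_1\in W$ tend to a point of $U\cap\partial W$, and let $\rho$ be its
distance to $U\setminus W$. Lemma~4 applies to $B=D(x_1,\rho)$ and provides a
point $y_0$. Take $s=\sqrt\rho$. Choose a cut-off function $\theta$ equal to
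$1$ on $D(y_0,s)$ and supported in $D(y_0,2s)$, with $|d\theta|\le2/s$. By
Lemmas 4(i) and 3(ii),
$$\int_{D(y_0,2s)}q(x_1,\cdot)^2\ge\varepsilon_0-C\rho/s,$$
where $C$ does not depend on $x_1$. For small $\rho$ the right side is at
least $\varepsilon_0/2$, and $\chi=1$ on $D(y_0,2s)$. As $G\le0$, we get
$$\mathcal E(x_1)\le\frac{\varepsilon_0^2}{8\pi}\log(2\sqrt\rho)
\longrightarrow-\infty.$$

By Lemma 3(iii), the function $\mathcal E+C|x|^2$, extended by $-\infty$
outside $W$, is therefore subharmonic on $U$. So the closed set $U\setminus W$
is polar ([Ra] 3.5.1).

Now fix one disc $B$ as above, with $\bar B\subset U$, and its point $y_0$.
For large $C$, the function $\psi(\cdot,y_0)+C|x|^2$ is bounded above on $W$
and has Laplacian at least $p(\cdot,y_0)^2$. A subharmonic function which is
bounded above extends subharmonically across a closed polar set ([Ra] 3.6.1).
Its Laplacian thus has finite mass on $\bar B$. This contradicts Lemma 4(ii).

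\stat{Proposition 2}{Let $a$ and $b$ be holomorphic curves on $\bar D$,
tangent to $E_1$ and $E_2$, with $a(1)=b(1)$. Assume that $a_{|\partial D}$
and $b_{|\partial D}$ have length at most $1/3$. Then the split germ $f$ which
they define at $(1,1)$ extends to $\bar D\times\bar D$.}

\pf By Lemma 2(i), $f$ extends to $\{1\}\times\bar D$ and to
$\bar D\times\{1\}$. By Lemma 2(iii), the germ $f(e^{is},e^{it})$ at the
origin extends to $N\times N$, where $N$ is a thin rectangular neighbourhood
of $[0,2\pi]$ in $\C$. This extension is $2\pi$-periodic in $t$ when $s$ is
near $0$, hence for all $s\in N$ by the identity theorem. Likewise it is
periodic in $s$. So $f$ extends to $A'\times A'$, for some open annulus $A'$
containing $\partial D$. Proposition~1 extends it to $A'\times D'$, with $D'$
a disc containing $\bar D$. A second application, with the variables
exchanged, completes the proof.

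\stat{Proposition 3}{Let $a,b:D\to X$ be holomorphic curves tangent to $E_1$
and $E_2$, with $a(0)=b(0)$. There is a split map $f:D\times D\to X$ with
$f(\cdot,0)=a$ and $f(0,\cdot)=b$.}

\pf It suffices to extend the split germ $f$ at the origin to
$\{|x|^{2n}+|y|^{2n}<1\}$ for every $n\geq1$. Fix $n$, and let $R\le1$ be
maximal such that $f$ extends to the convex domain
$\Omega=\{|x|^{2n}+|y|^{2n}<R\}$. Suppose that $R<1$. We show that $f$ extends
across each point of $\partial\Omega$. By convexity, extensions to small balls
centred on $\partial\Omega$ agree on overlaps, so this contradicts the choice
of $R$.

At points of the coordinate axes, Lemma 2(i) applies. Consider any other
boundary point. After an affine change of each variable separately, it is the
origin and
$$\Omega\supset\{\mathrm{Re}(x+y)>C(|x|^2+|y|^2)\}.$$
Hence there is $c>0$ such that, for small $\delta>0$, the domain $\Omega$
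contains
\begin{equation}
\{\mathrm{Re}(x+y)\ge2\delta,\quad|x-\delta|\le c\sqrt\delta,\quad
|y-\delta|\le c\sqrt\delta\}.
\end{equation}

Put $F(\delta,z)=f(\delta+z,\delta-z)$, and let $\mathcal A(\delta)$ be the
area of $F(\delta,\cdot)$ on $|z|\le c\sqrt\delta$. We bound it as in [O1].
Since $F_\delta=(P_1-P_2)F_z$, we have $|F_\delta|\le2\Lambda|F_z|$. Stokes'
theorem gives
$$\mathcal A'(\delta)\ge\int_{|z|=c\sqrt\delta}
\Big(\frac c{2\sqrt\delta}|F_z|^2-|F_\delta||F_z|\Big)|dz|,$$
which is non-negative for small $\delta$. So $\mathcal A(\delta)$ stays bounded
as $\delta\to0$. If $L(\tau)$ is the length of $F(\delta,\cdot)$ on the circle
$|z|=\tau$, the Cauchy--Schwarz inequality gives
$$\int_{2\delta}^{c\sqrt\delta}L(\tau)^2\,\frac{d\tau}\tau
\le2\pi\mathcal A(\delta).$$
We can therefore fix $\delta$ and $\tau\in[2\delta,c\sqrt\delta]$ with
$L(\tau)\le1/(20\Lambda)$.

By (8), the split map
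$$\varphi(s,t)=f(\delta+\tau e^{is},\ \delta-\tau e^{it})$$
is defined on the real triangle $0\le s\le t\le\pi$. On the diagonal,
$\varphi_s$ and $\varphi_t$ are the two components of the velocity of our
circle. So the integrals of $|\varphi_s|$ and $|\varphi_t|$ along the diagonal,
with respect to $ds$, are at most $1/20$.

Let $m(u)$ be the largest length of a horizontal or vertical segment in the
part $t-s\le u$ of the triangle. Applying (1) to segments which start on the
diagonal, we get $m\le e^m/20$. Since $m$ is continuous and $m(0)=0$, it
follows that $m<1$, and then that $m\le e/20<1/6$. In particular the sides
$s=0$ and $t=\pi$ have length less than $1/6$. The same argument applies to the
triangle $-\pi\le t\le s\le0$.

Let $D_0=D(\delta,\tau)$ and $z_0=\delta+\tau$. By (8), the curves
$f(\cdot,z_0)$ and $f(z_0,\cdot)$ are defined on $\bar D_0$. We have just shown
that their boundaries have length less than $1/3$. By Proposition~2, the germ
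of $f$ at $(z_0,z_0)$ extends to $\bar D_0\times\bar D_0$. The extension agrees
with $f$ on the convex set $\Omega\cap(\bar D_0\times\bar D_0)$. Since
$0\in D_0$, this is the required extension.

\medskip
The passage from rectangles to products is classical (compare [BH] and [O1]).
We give the details. When $E_1$ and $E_2$ are integrable, $X$ is covered by
\textit{product charts} $(\pi_1,\pi_2):N\simeq N_1\times N_2$, where the $N_i$
are balls and $E_i$ is tangent to the $i$-th factor. A holomorphic map
$f:Y_1\times Y_2\to X$ is called split if it sends $T_{Y_i}$ into $E_i$. In a
product chart, such a map satisfies
\begin{equation}
f(u,v)=\big(\pi_1f(u,v'),\ \pi_2f(u',v)\big)
\end{equation}
near any point $(u',v')$. On a connected domain it is thus determined by its
restrictions to the two slices through one point.

\stat{Lemma 5}{Assume that $E_1$ and $E_2$ are integrable. Let $Y_1$ and $Y_2$
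be simply connected complex manifolds, and let $a:Y_1\to X$ and $b:Y_2\to X$
be holomorphic maps tangent to $E_1$ and $E_2$, with $a(u_0)=b(v_0)$. There is
a unique split map $f:Y_1\times Y_2\to X$ with $f(\cdot,v_0)=a$ and
$f(u_0,\cdot)=b$.}

\pf Assume first that the $Y_i$ are balls. Using automorphisms, we take
$u_0=0$ and $v_0=0$. Given $(u,v)$, apply Proposition 3 to the curves
$x\mapsto a(xu)$ and $y\mapsto b(yv)$. This yields a split map $f_{u,v}$ on
$[0,1]^2$. Cut the square into cells, each mapped into a product chart. Cell
after cell, formula (9) continues the germ $f$ along $[0,u]\times[0,v]$. The
continuation restricts to $f_{u,v}$, which obeys the same formula, so it stays
in the chosen charts. Thus $f$ continues along every segment issuing from the
origin, and it extends to $Y_1\times Y_2$.

Now let only $Y_2$ be a ball. To an open set $N\subset Y_1$ associate the set
of split maps on $N\times Y_2$ which equal $a$ on $N\times\{v_0\}$. By the
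first case, this sheaf is locally constant. As $Y_1$ is simply connected, it is
constant, which proves the lemma in this case. The same argument over $Y_2$
gives the general case.

\medskip
\noindent\textit{Proof of Theorem 1}.$-$Assume first that $k=2$. Let $Y_i$ be
the universal cover of the leaf of $E_i$ through a fixed point, with base point
$o_i$. Let $\Phi:Y_1\times Y_2\to X$ be the map given by Lemma~5.

For each $v\in Y_2$, the map $\Phi(\cdot,v)$ is a universal covering of a leaf
of $E_1$. Indeed, let $Y_1'$ be the pointed universal cover of the leaf through
$\Phi(o_1,v)$. Let $\Phi':Y_1'\times Y_2\to X$ be the corresponding split map,
with $v$ as base point of $Y_2$. The maps $\Phi(\cdot,v)$ and
$\Phi'(\cdot,o_2)$ have pointed lifts $\gamma:Y_1\to Y_1'$ and
$\gamma':Y_1'\to Y_1$. By uniqueness,
$$\Phi=\Phi'\circ(\gamma\times\mathrm{id}),\qquad
\Phi'=\Phi\circ(\gamma'\times\mathrm{id}).$$
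So $\gamma'\gamma$ and $\gamma\gamma'$ are pointed lifts of the identity maps
of the two leaves, and $\gamma$ is an isomorphism. Likewise each
$\Phi(u,\cdot)$ is a universal covering of a leaf of $E_2$.

Let $N\simeq N_1\times N_2$ be a product chart, and let $\Phi(u,v)\in N$. Lift
the two plaques through this point by the coverings $\Phi(\cdot,v)$ and
$\Phi(u,\cdot)$. We obtain maps $\sigma_i:N_i\to Y_i$ passing through $u$ and
$v$. By uniqueness, $\Phi\circ(\sigma_1\times\sigma_2)$ is the identity of $N$.
Thus every point of $\Phi^{-1}(N)$ lies on a holomorphic section of $\Phi$ over
$N$. Source and target have the same dimension, so $\Phi$ is a covering map.
This settles the case $k=2$.

In general, the case $k=2$ gives for each $i$ a product
$\tilde X\simeq X_i\times X_i'$ inducing
$E_i\oplus(\oplus_{j\ne i}E_j)$. For $i\ge2$, the projection to $X_1$ factors
through $X_i'$. Its fibre $X_1'$ therefore splits off the factor $X_i$. By
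induction on the number of such splittings, the projections identify $X_1'$
with $X_2\times\cdots\times X_k$. The projections $\tilde X\to X_i$ for
$i\geq2$ factor through $X_1'$, and the theorem follows.

\medskip
\noindent\textit{Proof of Theorem 2}.$-$By grouping summands, it suffices to
prove that $E_2$ is integrable when $k=2$. The obstruction is the holomorphic
tensor
$$S:\Lambda^2E_2\to E_1,\qquad
S(e,e')=P_1[e,e']=(\nabla_{e'}P_1)e-(\nabla_eP_1)e',$$
and $|S(e,e')|\le|e||e'|$. As in [B] and [O2], the formula
$(v,e)\mapsto P_2[v,e]$ defines a holomorphic partial connection on $E_2$ along
$E_1$. In a chart it reads $P_2\partial_ve+(dP_2\cdot e)v$. So (2) shows that,
for any split map $f$, the vector $f_y$ is parallel along the curves
$f(\cdot,y)$.

Consider the holomorphic vector field on the total space of $E_2\oplus E_2$
whose value at $(e,e')$ is the horizontal lift of $S(e,e')$. Let
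$(a(x),e(x),e'(x))$ be an integral curve on a disc $|x|<\rho$, where $a$ is its
projection to $X$. Choose a holomorphic curve $b$ on some disc $|y|<\epsilon$,
tangent to $E_2$, with initial velocity $e(0)$. Proposition~3 gives a split map
$f$ on the product of the two discs, and $e(x)=f_y(x,0)$. Uniform hyperbolicity,
applied to the discs $f(x,\cdot)$, shows that $e$ is bounded. So is $e'$, and
hence so is $da/dx=S(e,e')$.

By completeness the integral curve stays in a compact set, so it extends to a
larger disc. It follows that every integral curve is defined on $\C$. But
uniform hyperbolicity forces the entire curve $a$ to be constant. Therefore
$S=0$.

\medskip
\noindent\textit{Proof of Corollary 1}.$-$Pull back the metric, by the
exponential map at any point, to a ball of fixed small radius. There are then
harmonic coordinates of uniform size with uniform $C^{1,\alpha}$ bounds on the
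metric ([JK]). The complex structure is parallel, so it obeys similar bounds.
In these coordinates $\nabla^{0,1}P_i=0$ is an overdetermined elliptic system
with uniformly H\"older coefficients. The interior Schauder estimate bounds
$|\nabla P_i|$ in terms of $\sup|P_i|$. The decomposition is thus Lipschitz.

\medskip
\noindent\textit{Proof of Corollary 2}.$-$Each leaf is a complete K\"ahler
manifold for the induced metric. The $P_i$ and their leafwise covariant
derivatives are continuous on the compact ambient manifold, hence bounded. In
the first case Theorem~1 applies. Suppose that some leaf is not uniformly
hyperbolic. Brody's lemma ([Br]) then gives a non-constant entire curve which
is a limit of discs tangent to $\mathcal F$, and so is itself tangent to
$\mathcal F$. In the second case Theorem~2 therefore applies.

\medskip
\noindent\textbf{Remarks}.$-$In the first three examples, $X$ is a simply
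connected domain in $\C^2$ with the coordinate splitting. It is not a product
of two plane domains, so the conclusion of Theorem 1 fails.

\medskip
1. \textit{The bound on $P_i$ is needed.} On the unit ball, put $t=1-|z|^2$ and
$\omega=i\partial\bar\partial t^{-4}$. This metric is complete. Up to
constants, it lies between $t^{-5}$ and $t^{-6}$ times the Euclidean metric,
and its first derivatives are $O(t^{-7})$. Its Christoffel symbols are thus
$O(t^{-2})$. Hence $|\nabla P_i|=O(t^{-2}\cdot t^{-3}\cdot t^5)$ is bounded.

\medskip
2. \textit{The bound on $\nabla P_i$ is needed.} We use the action-angle
description of toric metrics ([G]). Write the points of $\C^2\setminus\{0\}$ as
$(\sqrt a\,e^{i\theta_1},\sqrt b\,e^{i\theta_2})$. Put
$\omega=da\wedge d\theta_1+db\wedge d\theta_2$ and
$$H=a\log a+b\log b-\log(a+2b)-\log(2a+b).$$
The formulas $x=e^{H_a/2+i\theta_1}$ and $y=e^{H_b/2+i\theta_2}$ define a
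smooth proper self-map of $\C^2\setminus\{0\}$. Its Jacobian is a positive
multiple of $ab\det H''\ge1$, so it is a diffeomorphism. In the complex
coordinates $(\log x,\log y)$, the form $\omega$ has type $(1,1)$ and matrix
$(H'')^{-1}$. Being non-degenerate everywhere, it is a K\"ahler form in the
coordinates $(x,y)$.

The metric dominates $\frac12(d\log(a+2b))^2$, so it is complete. Put
$\alpha=1/(a+2b)$ and $\beta=1/(2a+b)$, so that $1/2\le\alpha/\beta\le2$. The
squared cosine of the angle between $\partial_x$ and $\partial_y$ is
$$\frac{H_{ab}^2}{H_{aa}H_{bb}}\le
\frac{4(\alpha^2+\beta^2)^2}{4(\alpha^2+\beta^2)^2+9\alpha^2\beta^2}
\le\frac{25}{34}.$$
The projections are therefore bounded.

\medskip
3. \textit{The K\"ahler condition is needed} ([B]). The complete Hermitian
metric $|dz|^2/|z|^2$ on $\C^2\setminus\{0\}$ descends, together with the
splitting, to a Hopf surface. So the splitting is Lipschitz.

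\medskip
4. \textit{In Theorem 2 it is not enough to exclude rational curves.} Give
$D^2\times\C$ the product of the Poincar\'e and Euclidean metrics. The
subbundles $\C\partial_z$ and $\ker(dz-x\,dy)$ form a Lipschitz decomposition,
and the second is not integrable.

\head{References}

\begin{list}{}{\leftmargin=0pt}
\item [] [B] A. Beauville, \emph{Complex manifolds with split tangent bundle},
Complex analysis and algebraic geometry, de Gruyter, 61--70, 2000.

\item [] [BH] R. Blumenthal, J. Hebda, \emph{De Rham decomposition theorems for
foliated manifolds}, Ann. Inst. Fourier, 33, 183--198, 1983.

\item [] [Br] R. Brody, \emph{Compact manifolds and hyperbolicity}, Trans.
Amer. Math. Soc., 235, 213--219, 1978.

\item [] [BPT] M. Brunella, J. V. Pereira, F. Touzet, \emph{K\"ahler manifolds
with split tangent bundle}, Bull. Soc. Math. France, 134, 241--252, 2006.

\item [] [D] S. Druel, \emph{Vari\'et\'es alg\'ebriques dont le fibr\'e tangent
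est totalement d\'ecompos\'e}, J. reine angew. Math., 522, 161--171, 2000.

\item [] [DPPT] S. Druel, J. V. Pereira, B. Pym, F. Touzet, \emph{A global
Weinstein splitting theorem for holomorphic Poisson manifolds}, Geom. Topol.,
26, 2831--2853, 2022.

\item [] [G] V. Guillemin, \emph{Kaehler structures on toric varieties},
J. Differential Geom., 40, 285--309, 1994.

\item [] [H] A. H\"oring, \emph{Uniruled varieties with split tangent bundle},
Math. Z., 256, 465--479, 2007.

\item [] [I] S. Ivashkovich, \emph{The Hartogs-type extension theorem for
meromorphic maps into compact K\"ahler manifolds}, Invent. Math., 109, 47--54,
1992.

\item [] [JK] J. Jost, H. Karcher, \emph{Geometrische Methoden zur Gewinnung
von a-priori-Schranken f\"ur harmonische Abbildungen}, Manuscripta Math., 40,
27--77, 1982.

\item [] [O1] OpenAI, \emph{Universal-cover splitting for compact K\"ahler
manifolds}, preprint, \texttt{github.com/openai/math}, September 2026.

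\item [] [O2] OpenAI, \emph{Integrability of split tangent bundles on
rationally connected manifolds}, preprint, \texttt{github.com/openai/math},
September 2026.

\item [] [R] G. de Rham, \emph{Sur la r\'eductibilit\'e d'un espace de
Riemann}, Comment. Math. Helv., 26, 328--344, 1952.

\item [] [Ra] T. Ransford, \emph{Potential theory in the complex plane},
Cambridge University Press, 1995.

\item [] [T] N. Trudinger, \emph{On imbeddings into Orlicz spaces and some
applications}, J. Math. Mech., 17, 473--483, 1967.
\end{list}

\end{document}
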